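# Cloaking by anomalous localized resonance occurs in three dimensions for fixed homogeneous isotropic materials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth bodies in $\mathbb R^3$, diffeomorphic to a ball and filled with one homogeneous isotropic negative material, for which cloaking by anomalous localized resonance occurs. The result holds in elastostatics, for all admissible Lamé constants, and in electrostatics. Neither the shape nor the real part of the material depends on the loss. The dissipated power diverges in the full limit of vanishing loss, and there is a sharp critical radius, which can be prescribed. We also obtain smooth bodies whose Neumann–Poincaré operator has an infinite-dimensional kernel.

## 1. Introduction

We treat two models together.

- **(E) Electrostatics.** The field $u$ is scalar and $\mathsf C\nabla u=\nabla u$.
- **(L) Elastostatics.** The field $u$ is a vector and $\mathsf C\nabla u=\lambda(\operatorname{div}u)I+\mu(\nabla u+\nabla u^T)$, with $\mu>0$ and $3\lambda+2\mu>0$.

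Let $\Omega\subset\mathbb R^3$ be bounded, with boundary $\Gamma$. A *source* is a distribution $f$ with compact support outside $\overline\Omega$. Let $u_\delta$ be the decaying solution of
$$-\operatorname{div}(\epsilon_\delta\mathsf C\nabla u_\delta)=f,\qquad \epsilon_\delta=-1+i\delta\ \text{ in }\Omega,\qquad \epsilon_\delta=1\ \text{ outside}.$$
The dissipated power is
$$E_\delta=\delta\int_\Omega\mathsf C\nabla u_\delta:\overline{\nabla u_\delta}.$$
Following [2], *cloaking by anomalous localized resonance* (CALR) occurs if, as $\delta\downarrow0$, we have $E_\delta\to\infty$ while $u_\delta$ stays bounded outside a fixed ball.

### Previous results

In two dimensions, CALR with fixed homogeneous materials is due to Milton and Nicorovici [12] and Ammari, Ciraolo, Kang, Lee and Milton [2] for (E). For (L) it is due to Ando, Ji, Kang, Kim and Yu [5]; see also [6]. For bounded structures in three dimensions, the following was known.

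- In model (E), CALR does not occur for concentric balls [3]. Ando, Kang, Miyanishi and Nakazawa [7] excluded it for smooth strictly convex bodies, and raised the question whether it can occur for non-convex ones.
- In model (E), CALR occurs for specially designed anisotropic or inhomogeneous shells [4, 14].
- In model (L), Deng, Li and Liu [9] computed the Neumann–Poincaré spectrum of the ball. They obtained CALR, with $\limsup E_\delta=\infty$, for concentric balls whose elastic moduli are retuned as $\delta$ changes. See also [11].

To my knowledge, no bounded three-dimensional example with fixed homogeneous isotropic materials was known in either model.

### New results

Use cylindrical coordinates $(r,\theta,z)$. For points $p,y$ with meridian coordinates $(r,z)$ and $(r',z')$, define $d(p,y)\in[0,\infty]$ by
$$\cosh d(p,y)=\frac{r^2+r'^2+(z-z')^2}{2rr'}.$$
This is the hyperbolic distance in the meridian half-plane. The *effective radius* of an exterior point is $r_\Gamma(p)=\exp d(p,\Gamma)>1$. It tends to infinity as $|p|\to\infty$. Put $r_f=\min_{\operatorname{supp}f}r_\Gamma$, and let $\Phi$ be the fundamental solution of $-\operatorname{div}\mathsf C\nabla$.

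**Theorem 1.** *Fix either model, and numbers $1<R<R_1$ and $\ell>0$. There is a body of revolution $\Omega$, with $C^\infty$ boundary and diffeomorphic to a ball, with the following properties. The region*
$$\mathcal C=\{1<r\le R_1,\ |z|\le\ell\}$$
*lies outside $\overline\Omega$, and $r_\Gamma=r$ on $\mathcal C$. Moreover:*

**(a) Resonance.** *Let $p\in\mathcal C$ have radial coordinate $r<R$. Then*
$$E_\delta=\delta^{-1+\frac{\log r}{\log R}+o(1)}\longrightarrow\infty\qquad(\delta\downarrow0)$$
*for each of the following sources:*

- *in (E), every dipole $a\cdot\nabla\delta_p$ with $a\in\mathbb R^3\setminus\{0\}$;*
- *in (L), every point torque $\operatorname{curl}(a\delta_p)$ with $a\in\mathbb R^3\setminus\mathbb Re_z$, and the force dipole $\mathsf M\nabla\delta_p$ for almost every real matrix $\mathsf M$.*

**(b) Localization.** *For every source $f$, the field $u_\delta-\Phi*f$ converges uniformly, with all derivatives, on every closed set outside $\overline\Omega$ on which $\inf r_\Gamma>R^2/r_f$. In particular, it converges outside a ball that does not depend on $f$.*

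**(c) Sharpness.** *If $r_f>R$, then $E_\delta\to0$.*

Thus CALR occurs for all the sources in (a). Section 8 also shows that the corresponding polarizable particles become invisible in the sense of [12].

**Theorem 2.** *In either model there is a $C^\infty$ body of revolution, diffeomorphic to a ball, whose Neumann–Poincaré operator has an infinite-dimensional kernel.*

The bodies are obtained from a fixed point theorem and depend on the model. We make no claim about generic or real-analytic shapes.

### Method and credits

We reduce the problem to a scalar operator which, on the angular mode $m$ of the surface $r=\rho(z)$, is essentially
$$-\partial_z^2-m^2\rho''/\rho+O(1).$$
Our body is a capped circular rod with a slightly non-convex collar. The collar carries infinitely many small ripples. Their amplitudes are tuned so that the distance from zero to the spectrum of mode $m$ is at least $R^{-2m}$ for all large $m$, with equality along a sequence whose consecutive ratios tend to one.

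The same differential expression governs infinitesimal bendings, and tuning a profile to produce one null mode goes back to Cohn-Vossen [8]. The ripples are modelled on Wigner–von Neumann potentials. In (E), the principal symbol used below is known [13], as is the vanishing of the subprincipal symbol [10]. Determining the elastic symbol from the sphere and the cylinder is an idea of Rozenblum [16].

## 2. Reduction to a scalar operator

We consider surfaces $r=\rho(z)$, $z_-\le z\le z_+$, where $\rho^2$ is smooth, positive inside the interval, and has simple zeros at $z_\pm$. With $\gamma=(1+\rho'^2)^{1/2}$, the meridian and azimuthal curvatures are
$$\kappa_1=-\rho''/\gamma^3,\qquad\kappa_2=1/(\rho\gamma).$$
Thus $\kappa_2>0$ everywhere, and $\kappa_1>0$ near the poles. Let $s$ be meridian arclength, $\nu$ the outer normal, and $\mathrm{II}$ the second fundamental form, taken positive on spheres.

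Let $O_\alpha$ be rotation about the axis. A field has *mode $m$* if $g(O_\alpha y)=e^{im\alpha}O_\alpha g(y)$, where the last $O_\alpha$ is omitted for scalars. All the boundary operators below preserve modes. We write $\|\cdot\|_n$ for the $H^n(\Gamma)$ norm and $\|\cdot\|=\|\cdot\|_0$.

Let $\Lambda_-\ge0$ and $\Lambda_+>0$ be the interior and exterior Dirichlet-to-Neumann maps. Put
$$\Lambda=\Lambda_++\Lambda_-,\qquad P=\Lambda_+-\Lambda_-.$$
We use the following standard facts (see [1, 16]).

- The single layer operator is $S=\Lambda^{-1}$, and the Neumann–Poincaré operator is $K=\frac12\Lambda^{-1}P$. The latter is self-adjoint on $H^{1/2}$ for the inner product $(\Lambda\cdot,\cdot)$, with spectrum in $[-\frac12,\frac12]$.
- These are classical pseudodifferential operators whose full symbols depend only on the local geometry. They depend continuously on the surface in the $C^\infty$ topology, and smoothly along smooth families.
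- In (L), the principal symbols of $\Lambda_\pm$ have the eigenvectors $n_0=\nu\times\hat\xi$, $n_1=i\hat\xi-\nu$, $n_2=i\hat\xi+\nu$, where $\hat\xi=\xi/|\xi|$. With $\varkappa=(\lambda+3\mu)/(\lambda+\mu)>1$, the eigenvalues are
$$\Lambda_+:\ \mu|\xi|\,(1,\ 2,\ 2/\varkappa),\qquad\Lambda_-:\ \mu|\xi|\,(1,\ 2/\varkappa,\ 2).\tag{2.1}$$

Let $B=(-\Delta_\Gamma)^{1/2}$, with $B^{-1}=0$ on constants. In (E), put $T=I$ and $G=0$. In (L), put
$$T=\nu\times\nabla_\Gamma B^{-1},\qquad\Pi=I-TT^*.$$
Then $T$ is a partial isometry. By (2.1), $PT$ has order zero, and $D=\Pi P\Pi+TBT^*$ is self-adjoint and elliptic of order one. Define $G=\Pi\eta(D)\Pi$, where $\eta$ is smooth, real, and equal to $1/x$ for $|x|\ge1$. The operator $G$ has order $-1$.

In both models set
$$\widetilde T=T-GPT,\qquad Q=T^*P\widetilde T.$$
The operator $Q$ is scalar, real, self-adjoint and of order zero. Block elimination gives
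$$P\widetilde T=TQ,\qquad I=\widetilde TT^*+GP,\tag{2.2}$$
modulo smoothing operators. These errors vanish on all sufficiently large modes, uniformly over compact families of surfaces. Indeed, normalized eigenfunctions of $D$ with eigenvalue in $[-1,1]$ are bounded in $H^1$. On such a mode, whenever $Q$ is invertible,
$$P^{-1}=\widetilde TQ^{-1}\widetilde T^*+G.\tag{2.3}$$

Put $c=1$ and $\mathbf e=1$ in (E). Put $c=3\mu$ and $\mathbf e=e_z$ in (L).

**Lemma 3.** *The principal symbol of $Q$ is $c\,\mathrm{II}(\hat\xi^\perp,\hat\xi^\perp)$. If $\beta>0$ is smooth and rotation invariant, then*
$$H:=c^{-1}\beta BQB\beta=\mathcal L+Y,$$
*where $Y$ is self-adjoint of order zero and*
$$(\mathcal L\psi,\psi)=\int_\Gamma\beta^2\big(\kappa_2|\partial_s\psi|^2+\kappa_1\rho^{-2}|\partial_\theta\psi|^2\big).$$
*On an open band where $\rho=\beta=1$, the principal symbol of $Y$ vanishes at $\xi_z=0$.*

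*Proof.* **The cylinder.** Suppose $\rho=1$ on a band, and let $\chi(z)$ be a cutoff supported there. For $m>0$, the fields $\mathbf e\,e^{im\theta}r^{\mp m}$ solve the equation and have opposite tractions on $r=1$.

Inside the set $\{\chi=1\}$, they differ from the exterior and interior extensions of $\chi\mathbf e e^{im\theta}$ by solutions with zero Dirichlet data. By local boundary regularity, these differences are $O(m)$ in every local Sobolev norm. Since they have mode $m$, they are $O(m^{-\infty})$. Hence $P(\chi\mathbf e e^{im\theta})=O(m^{-\infty})$ there.

On the same set, $T^*(\chi\mathbf e e^{im\theta})$ is a unimodular constant times $e^{im\theta}$, up to $O(m^{-\infty})$. The identity $QT^*=\widetilde T^*P$ and pseudolocality give
$$Q(\chi e^{im\theta})=O(m^{-\infty})\quad\text{locally inside }\{\chi=1\}.\tag{2.4}$$

**The principal symbol.** It equals that of $T^*PT$, and is therefore the second term in the expansion of a product of nominal order one. Write $\Gamma$ as a graph over its tangent plane. By the symbol calculus, this term is a universal polynomial in the derivatives of the graph function. By scaling it is linear in $\mathrm{II}$. Rotation and reflection invariance leave only
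$$c'\,\mathrm{II}(\hat\xi^\perp,\hat\xi^\perp)+c''\,\mathrm{II}(\hat\xi,\hat\xi).$$
Equation (2.4) gives $c''=0$.

On the unit sphere in (E), $P=(n+1)-n=1$ on harmonics of degree $n$. In (L), on the fields $\nu\times\nabla Y_n$ with $Y_n$ a spherical harmonic, one has $\Lambda=\mu(2n+1)$ and $K=3/(4n+2)$ by [9]. So $P=3\mu$ on these fields. Thus $c'=c$.

**The next term.** On formal symbols $\sum a_j$, with $a_j$ homogeneous of integer degree $j$, define $(\iota a)_j(y,\xi)=(-1)^ja_j(y,-\xi)$. This involution respects products and adjoints, and it fixes differential operators.

The kernel $\Phi$ is even of degree $-1$, and $\nabla\Phi$ is odd of degree $-2$. In the Taylor expansion of a layer kernel in a chart, each increase of the degree by one reverses the parity. Taking Fourier transforms gives $\iota S=-S$ and $\iota K=-K$. Hence $\iota P=P$.

Uniqueness of formal square roots gives $\iota B=-B$. In (L) it follows that $\iota T=-T$ and $\iota\Pi=\Pi$. Also $\iota G=G$, because $G$ is the formal inverse of $\Pi P\Pi$ on the range of $\Pi$. Thus $\iota H=H$ in both models.

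Now $H-\mathcal L$ has order at most one, and $\iota$-invariance makes its symbol of order one odd in $\xi$. The operator is also real and self-adjoint, which makes that symbol even. So the symbol vanishes.

The last assertion follows from (2.4), since $\mathcal Le^{im\theta}=0$ on the band. ∎

The symbols of $Q$ and $\partial_\theta$ have no common zero, because $\kappa_2>0$ everywhere and $\mathrm{II}>0$ at the poles. The pair is therefore elliptic. On mode $m$ this gives
$$\|\psi\|_{n+1}\le C\big(\|Q\psi\|_{n+1}+(1+|m|)\|\psi\|_n\big).$$
Iterating and using (2.2), we obtain, for every distribution $g$ of mode $m$ and every $n\ge0$,
$$\|g\|_n\le C_n(1+|m|)^{C_n}\big(\|Pg\|_n+\|g\|_{-2}\big).\tag{2.5}$$
The constants are locally uniform in the surface.

Let $P_m$ be the restriction of $P$ to smooth fields of mode $m$. By (2.5) and Rellich's theorem, $\ker P_m$ is finite-dimensional, its dimension is upper semicontinuous in the surface, and the range of $P_m$ is its orthogonal complement.

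## 3. Removing kernels

A kernel in a single mode would produce a resonance visible at infinity. We first show that kernels can be avoided.

**Proposition 4.** *Let $J_0\subset(z_-,z_+)$ be a closed interval of positive length. There are arbitrarily $C^\infty$-small perturbations of $\rho$, supported in $J_0$, for which every $P_m$ is injective.*

*Proof.* By Baire's theorem it suffices to prove density for one fixed $m$. If density fails, upper semicontinuity gives an open set $\mathcal U$ of perturbations on which $\dim\ker P_m$ is a positive constant. We derive a contradiction, first for (L). Call the part of $\Gamma$ over the interior of $J_0$ the *patch*.

Take $\Gamma\in\mathcal U$ and move it with normal velocity $v(s)$ supported in the patch. This gives surfaces $\Gamma_\varepsilon$. Let $\Pi_0$ be the orthogonal projection onto $\ker P_m(\Gamma)$. By (2.5) and compactness, $P_m(\Gamma_\varepsilon)+\Pi_0$ is invertible for small $\varepsilon$. Its inverse is uniformly bounded in each Sobolev norm, and so is smooth in $\varepsilon$ on smooth data. The space
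$$(P_m(\Gamma_\varepsilon)+\Pi_0)^{-1}\ker P_m(\Gamma)$$
contains $\ker P_m(\Gamma_\varepsilon)$ and has the same dimension. Thus every $g\in\ker P_m(\Gamma)$ extends to a smooth family of kernel elements.

The kernel is spanned by fields fixed under complex conjugation combined with reflection in a meridian plane. We use only these. In the frame $(e_s,e_\theta,\nu)$, their components are real after removing $e^{im\theta}$ and a factor $i$ from each component with exactly one index $\theta$.

**Step 1: the first variation.** Let $u^\pm$ be the extensions of $g$, with stresses $\sigma^\pm=\mathsf C\nabla u^\pm$. The equation $Pg=0$ says that $\tau:=\sigma^+\nu=-\sigma^-\nu$. Let $e_T$ be the common tangential strain. The tensor $\sigma_T=(\sigma^++\sigma^-)/2$ is tangential, and
$$\sigma_T=2\mu e_T+\frac{2\lambda\mu}{\lambda+2\mu}(\operatorname{tr}e_T)I_T.$$
This is a positive definite linear function of $e_T$.

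Put $\mathsf A=\mu I+(\lambda+\mu)\nu\otimes\nu$. Then $\partial_\nu u^+-\partial_\nu u^-=2\mathsf A^{-1}\tau$. Let a dot denote the $\varepsilon$-derivative at a fixed point of space. Differentiating the transmission conditions and using $\operatorname{div}\sigma^\pm=0$ gives
$$\dot u^+-\dot u^-=-2v\mathsf A^{-1}\tau,\qquad(\dot\sigma^++\dot\sigma^-)\nu=2\operatorname{div}_\Gamma(v\sigma_T).\tag{3.1}$$
Hence
$$P\dot u^-=2\Lambda_+(v\mathsf A^{-1}\tau)-2\operatorname{div}_\Gamma(v\sigma_T).\tag{3.2}$$
Pair this with $g$. Since $v$ is arbitrary, we get
$$\sigma_T:e_T-\mathsf A^{-1}\tau\cdot\tau=0\quad\text{on the patch},\tag{3.3}$$
in terms of the real components.

This identity holds for all surfaces in $\mathcal U$ and all the kernel elements under consideration. We may therefore differentiate it, and likewise each identity deduced from it below. Any solution of (3.2) may be used, since adding a kernel element only changes the chosen family. By linearity we may also use complex $v$.

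Take $v=\chi(s)e^{iNs}$ with $N\to\infty$, and work where $\chi=1$. At the covector $ds$, the symbol of $Q$ is $q=c\kappa_2>0$. So (2.3) provides a microlocal parametrix, and (3.2) has a solution equal to $e^{iNs}$ times an asymptotic series in $N$. The $O(N^{-\infty})$ remainder is removed using (2.5). In the next two steps a prime denotes the total $\varepsilon$-derivative of a component in the moving frame, and we omit the factor $v$.

**Step 2: order $N^2$.** From (2.1) and (3.2),
$$\dot u^\pm=2Nq^{-1}(\tau_\theta-i\sigma_{T,s\theta})e_\theta+O(1).$$
Up to $O(N)$, we have $\sigma_{T,s\theta}'=i\mu N\dot u_\theta^+$ and $\tau_\theta'=-\mu N\dot u_\theta^+$. The derivatives of the other components are $O(N)$. The derivative of (3.3) is therefore
$$4N^2q^{-1}(\tau_\theta^2+\sigma_{T,s\theta}^2)+O(N).$$
It follows that $\tau_\theta=\sigma_{T,s\theta}=0$.

**Step 3: order $N$.** Now $\dot u^\pm=O(1)$. Write the leading meridian part of $\dot u^\pm$ as $p_1^\pm n_1+p_2^\pm n_2$, with $\hat\xi=e_s$. Put $J_l=p_l^+-p_l^-$ for $l=1,2$, and $\sigma=\sigma_{T,ss}$. Equations (2.1) and (3.1) give
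$$J_1+J_2=\frac{2i\tau_s}\mu,\qquad J_2-J_1=\frac{-2\tau_\nu}{\lambda+2\mu},\qquad\frac{p_1^-}\varkappa-p_1^+=p_2^--\frac{p_2^+}\varkappa=\frac\sigma{2\mu}.$$
Hence
$$p_1^+=-\frac{\varkappa\sigma/(2\mu)+J_1}{\varkappa-1},\qquad p_2^+=\varkappa\,\frac{\sigma/(2\mu)+J_2}{\varkappa-1}.$$
The frame rotates according to $e_s'=iN\nu$ and $\nu'=-iNe_s$. Up to $O(1)$, we obtain
$$\begin{aligned}
e_{T,ss}'&=-N(p_1^++p_2^+)+iN\tau_s/\mu=N\tau_\nu/\mu,\\
\tau_\nu'&=2\mu N(p_1^+-p_2^+/\varkappa)-2iN\tau_s=-N\tfrac{\lambda+2\mu}\mu(\sigma+2i\tau_s),\\
\tau_s'&=-2i\mu N(p_1^++p_2^+/\varkappa)+iN\big(\tfrac{2\mu}{\lambda+2\mu}\tau_\nu-\sigma\big)=2iN\tau_\nu,
\end{aligned}$$
while $e_{T,\theta\theta}'=O(1)$.

The derivative of (3.3) is now $4N\sigma\tau_\nu/\mu+O(1)$, so $\sigma\tau_\nu=0$. Differentiating this identity and taking real parts shows that $\tau_\nu^2$ is a positive multiple of $\sigma^2$. Thus $\sigma=\tau_\nu=0$. Differentiating $\tau_\nu=0$ gives $\tau_s=0$. So $\tau=0$, and (3.3) gives $e_T=0$.

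**Step 4.** The fields $u^\pm$ now have equal Cauchy data on the patch. They join to form a real-analytic solution whose strain vanishes on the patch.

Nowhere analytic profiles are dense, so we may choose $\Gamma\in\mathcal U$ with a nowhere analytic patch. A nonzero analytic function cannot vanish on such a surface. Otherwise one of its derivatives would vanish on the surface and have nonzero gradient at some point of it, making the surface analytic there. So the strain vanishes identically, and $u^+$ is a decaying rigid motion. Hence $g=0$, a contradiction.

In (E), take $\mathsf A=1$, $\tau=\partial_\nu u^+$ and $\sigma_T=e_T=\nabla_\Gamma g$. Step 2 gives $\tau=\partial_sg=0$. Then (3.3) gives $\nabla u^\pm=0$ on the patch, and Step 4 applies. ∎

## 4. A family of surfaces

Let $\ell_0=2\ell+2$ and $Z=[-\ell_0,0]$. We translate the origin so that $\mathcal C$ lies over $[-\ell_0+1,-1]$.

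Choose a profile $\rho_0$ such that, with $w_0=\rho_0''/\rho_0$:

1. $\rho_0=1$ on $Z$, and $w_0<0$ for $z<-\ell_0$;
2. for some $z_*>0$, we have $w_0>0$ on $(0,z_*)$, $w_0'(z_*)<0$, and $w_0<0$ for $z>z_*$;
3. $w_0=z^{-4}e^{-2/z}$ for small $z>0$;
4. $\int_0^{z_*}\sqrt{w_0}\,dz=\pi/L$ for an odd integer $L\ge3$;
5. $\max\rho_0<1+R_1^{-2}$.

To construct it, take $z_*$ small and $L$ large, and choose a small $w_0$ satisfying 2–4 up to a point slightly beyond $z_*$. Solve $\rho_0''=w_0\rho_0$, and close both ends with strictly concave profiles.

Fix a compact interval $I=[z_L,z_R]\subset(z_-,z_+)$ whose interior contains $[-\ell_0,z_*]$. By Proposition 4, applied to the left of $I$, we may assume that every $P_m$ is injective on the resulting surface $\Gamma_0$.

Regard $k_0=\sqrt{w_0}$ as a function of $x=\int_0^z\sqrt{w_0}$. For small $z$ we have $x=e^{-1/z}$. Thus $k_0(x)=x\log^2x$ on an interval $(0,x_1]$. We take $x_1<e^{-3}$, so that $k_0$ is increasing there.

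Let $m_j$ be the least integer such that
$$m_j\ge e^{\sqrt j},\qquad m_j\equiv(L-1)/2\pmod L.$$
Fix $b\in C_c^\infty(1,2)$ with $b\ge0$ and $\int b=4$. Put $X_j=j^3/m_j$ and $b_j(x)=X_j^{-1}b(x/X_j)$. For a large $j_1$ and $t\in\mathcal T=\prod_{j\ge j_1}[0,1]$, define
$$\zeta(x)=\sum_jt_jb_j(x)\frac{\sin2m_jx}{2m_j},\qquad k=k_0e^\zeta,\qquad z(x)=\int_0^x\frac{dx'}{k(x')}.$$
On $\operatorname{supp}b_j$ we have $|\log x|\asymp\sqrt j$, and only $O(\sqrt j)$ terms of the sum are nonzero. Therefore
$$|\zeta|\le C|\log x|^{-5},\qquad|\zeta'|\le C|\log x|/x,\qquad|(x\partial_x)^n\zeta|\le C_n|\log x|^{6n}.\tag{4.1}$$

Define $w=w_t$ as follows. For $z\le0$, let $w=w_0$. For $0<x\le x_1$, let $w(z(x))=k(x)^2$. Beyond $z_1=z(x_1)$, let $w$ be the matching translate of $w_0$.

Since $\partial_z=e^\zeta\log^2x\cdot x\partial_x$, every $z$-derivative of $w$ is $O(x^2|\log x|^C)$. Also $z\asymp1/|\log x|$. So $w$ is smooth and flat at $0$, uniformly in $t$.

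Solve $\rho''=w\rho$ on a neighbourhood of $I$, with $\rho=\rho_0$ for $z\le0$. Join the solution to $\rho_0$ by a fixed cutoff to the right of $I$. This defines surfaces $\Gamma_t$.

The map $t\mapsto\Gamma_t$ is continuous from the product topology to $C^\infty$. If $t_j=0$ for $j<j_0$, then $\Gamma_t\to\Gamma_0$ uniformly as $j_0\to\infty$. Fix $j_1$ so large that all $\Gamma_t$ satisfy property 5 and have $\kappa_1$ uniformly positive outside the interior of $I$.

For $p=(r,\theta,z_0)\in\mathcal C$, the inequality $d(p,y)\le\log r$ is equivalent to
$$(z'-z_0)^2\le(r'-1)(r^2-r').$$
We have $\rho\le1$ for $z\le0$, and $\rho<1+R_1^{-2}$ everywhere. Hence
$$(1,z_0)\text{ is the unique nearest meridian point to }p,\qquad r_\Gamma(p)=r.\tag{4.2}$$

## 5. The phase shift produced by a ripple

Let $\mathcal B_j$ be the set of integers in $\big[\frac{m_{j-1}+m_j}2,\frac{m_j+m_{j+1}}2\big)$. For a fixed constant $C_0$, consider real solutions of
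$$\psi''+(m^2w-V)\psi=0\quad\text{on }[0,z_1],\qquad|V|\le C_0.\tag{5.1}$$
Introduce Prüfer variables by $\psi=A\cos\omega$ and $\psi'=-mkA\sin\omega$. As functions of $x$, they satisfy
$$\begin{aligned}
\omega_x&=m-\tfrac12(\log k)_x\sin2\omega+O(1/(mk^2)),\\
(\log(kA^2))_x&=(\log k)_x\cos2\omega+O(1/(mk^2)).
\end{aligned}\tag{5.2}$$
On $[1/m,x_1]$ the error terms are $O(1/x)$, and their $L^1$ norms tend to zero.

Put $\vartheta_*=\frac12\arcsin(\tanh2)$, and note that $\pi/6<\vartheta_*<\pi/4$.

**Lemma 5.** *Let $m\in\mathcal B_j$. The following hold uniformly in $t$ and $V$ as $m\to\infty$.*

(i) *For every nonzero solution, the values of $kA^2$ on $[1/m,x_1]$ are comparable.*

(ii) *Suppose $\psi(0)=1$ and $\psi'(0)=O(1)$. Normalize $\omega$ to lie in $(-\pi/2,\pi/2)$ near $z=0$. Then*
$$\omega(x_1)=mx_1-\pi/4+\vartheta+o(1),$$
*where $\vartheta=0$ if $t_j=0$, and $\vartheta=\vartheta_*$ if $t_j=1$ and $m=m_j$.*

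*Proof.* **Averaging.** We claim that, for fixed $N\ge1$ and $N/m\le x\le x_1$,
$$\int_{N/m}^x(\log k)_xe^{2i\omega}\,dx'=\frac{t_j}2\int_{N/m}^xb_je^{2i(\omega-m_jx')}\,dx'+O(1/N)+o(1).\tag{5.3}$$
Put $\phi=\omega-mx$. By (4.1) and (5.2), $|\phi_x|\le C|\log x|/x$. With $\alpha_l=b_l-ib_l'/(2m_l)$, we have
$$\zeta'e^{2i\omega}=\frac12\sum_lt_l\big(\alpha_le^{2i(m+m_l)x}+\bar\alpha_le^{2i(m-m_l)x}\big)e^{2i\phi}.$$
Call the term containing $\bar\alpha_j$ resonant. One integration by parts bounds the integral of any other term, over any interval, by
$$\frac{C\sqrt l}{X_l|m\pm m_l|}=Cl^{-5/2}\frac{m_l}{|m\pm m_l|}.$$
The last fraction is $O(\sqrt l)$. For $l<j/2$ it is $O(e^{-\sqrt j/4})$. So the nonresonant terms contribute $O(1/j)$ in total. In the resonant term, replacing $\bar\alpha_j$ by $b_j$ costs $O(j^{-3})$.

These bounds and (5.2) also show that $\phi=\phi_1+O(1/j)$, where $|\phi_1'|\le C/x$. In the remaining integral $\int(\log k_0)'e^{2i\omega}$, replacing $\phi$ by $\phi_1$ costs $O(j^{-1}\log m)=o(1)$. Since $(\log k_0)'=O(x^{-1})$ and $(\log k_0)''=O(x^{-2})$, integration by parts then gives $O(1/N)$. This proves (5.3). Taking $N=1$ proves (i).

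**The initial phase.** For $x'<x$ we have $z(x)-z(x')\le C\log(x/x')/\log^2x$. It follows that
$$\int_0^{z(x)}(z(x)-z')\,m^2w\,dz'\le Cm^2x^2,\qquad\int_0^{z(x)}m^2w\,dz'\le Cm^2x^2\log^2x.\tag{5.4}$$
Fix a small $\varepsilon>0$. The Volterra equation for (5.1) gives $\psi=1+O(\varepsilon^2)+o(1)$ for $x\le\varepsilon/m$. It also gives $\psi'/\log^2m=O(\varepsilon^2)+o(1)$ at $x=\varepsilon/m$.

Use the variable $\xi=mx\in[\varepsilon,N]$. The function $\tilde k=k/k_0(1/m)$ tends uniformly to $\xi$, and (5.1) becomes
$$(\tilde k\psi_\xi)_\xi+(\tilde k+o(1))\psi=0,\qquad\tilde k\psi_\xi=\psi'/\log^2m.$$
The limit is Bessel's equation of order zero. Letting $m\to\infty$ and then $\varepsilon\to0$ selects the Bessel function $J_0$. Its classical asymptotics give
$$\omega(N/m)=N-\pi/4+O(1/N)+o(1).$$

**Conclusion.** By (5.2) and (5.3), the function $\vartheta(x)=\phi(x)+\pi/4$ is $O(1/N)+o(1)$ on $[N/m,x_1]$ if $t_j=0$. If $t_j=1$ and $m=m_j$, it satisfies
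$$\vartheta(x)=\frac14\int_{N/m}^xb_j\cos2\vartheta\,dx'+O(1/N)+o(1).$$
The solution without error terms ends with $\sin2\vartheta=\tanh(\frac12\int b_j)=\tanh2$. Apply Gronwall's inequality and let $N\to\infty$. ∎

## 6. Tuning all modes at once

In Lemma 3 choose $\beta=\gamma$ over $I$, extended to $\Gamma_t$ continuously in $t$. We identify $\psi(z)e^{im\theta}$ with $\psi$ and drop the factor $2\pi$ from integrals. The part of the form of $\mathcal L$ that lies over $I$ is then
$$\int_I\big(|\psi'|^2-m^2w|\psi|^2\big)\,dz.\tag{6.1}$$
The part over the two caps outside $I$ is at least $C^{-1}m^2\|\psi\|^2_{L^2(\mathrm{caps})}$.

Thus $H$, on mode $m$, is bounded below and has compact resolvent. Its eigenvalues $h_{m,1}\le h_{m,2}\le\cdots$ are continuous in $t$. Put $n_m=\lfloor m/L+1/2\rfloor$.

**Lemma 6.** *There is $M$ such that, for all $t\in\mathcal T$ and all $m\ge M$ with $m\in\mathcal B_j$:*

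- *if $t_j=0$, then $h_{m,n_m}\le-1/m$ and $h_{m,n_m+1}\ge1/m$;*
- *if $t_j=1$ and $m=m_j$, then $h_{m,n_m+1}<0$.*

*Proof.* **Comparison with differential operators.** Let $\chi$ be supported in the interior of $Z$. By the last part of Lemma 3, $Y\chi=Y_1\partial_z\chi+Y_2$, where $Y_1$ and $Y_2$ have order $-1$. On mode $m$, therefore,
$$\|Y\chi\psi\|\le C_\chi m^{-1}\big(\|\psi'\|_{L^2(Z)}+\|\psi\|\big).\tag{6.2}$$
Split $\psi=\chi\psi+(1-\chi)\psi$, and let $\chi$ increase slowly to $1_Z$ as $m\to\infty$. This gives
$$|(Y\psi,\psi)|+\frac{\|\psi\|^2}m\le\eta_m\int_Z|\psi'|^2+\int_IW_m|\psi|^2+C\|\psi\|^2_{L^2(\mathrm{caps})}.$$
Here $\eta_m\to0$ and $0\le W_m\le C_0$. Moreover $W_m=C_0$ off $Z$, and $W_m\to0$ pointwise inside $Z$. These choices are independent of $t$.

Define
$$\mathfrak h^\pm(\psi)=\int_I\big((1\pm\eta_m1_Z)|\psi'|^2-m^2w|\psi|^2\pm W_m|\psi|^2\big)\,dz,$$
with Dirichlet conditions for $\mathfrak h^+$ and Neumann conditions for $\mathfrak h^-$. For large $m$, the form of $H+1/m$ is at most $\mathfrak h^+$ on $H_0^1(I)$, and the form of $H-1/m$ is at least $\mathfrak h^-(\psi|_I)$. By min–max, it suffices to show that both $\mathfrak h^\pm$ have exactly $n_m$ negative eigenvalues in the first case, and $n_m+1$ in the second.

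**The left solution.** On $[z_L,0]$, both forms are uniformly coercive on $H^1$ functions vanishing at $0$. Otherwise there would be an $H^1$-normalized sequence whose form values have nonpositive upper limit. The term $m^2|w||\psi|^2$ forces every uniform limit of this sequence to vanish for $z\le-\ell_0$. Then $\int W_m|\psi|^2\to0$, so $\int|\psi'|^2\to0$, a contradiction.

Hence the zero-energy solution satisfying the boundary condition at $z_L$ has no zero in $(z_L,0]$. Normalize it by $\psi(0)=1$. It minimizes the form on $[z_L,0]$ under this constraint, and the minimum equals $\psi'(0+)$. The test function $(z+\ell_0)_+/\ell_0$ and coercivity show that the minimum is $O(1)$. So Lemma 5(ii) applies.

**The right solution.** On $[z_1,z_R]$ the equation is a translate of a fixed equation with one simple turning point. By the Airy asymptotics [15, Ch. 11], the solution satisfying either boundary condition at $z_R$ is proportional, in the oscillatory region, to
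$$k^{-1/2}\big(\cos(m(\pi/L-x)-\pi/4)+o(1)\big),$$
with the corresponding formula for its derivative. On the branch that counts zeros from $z_R$, its Prüfer angle is
$$\omega_R(x_1)=-m(\pi/L-x_1)+\pi/4+o(1).$$

**Counting.** By Sturm's theorem, the number of negative eigenvalues is the number of integers $l\ge0$ such that
$$l<\frac{\omega(x_1)-\omega_R(x_1)}\pi=\frac mL-\frac12+\frac\vartheta\pi+o(1).$$
Since $L$ is odd, $m/L-1/2$ has distance at least $1/(2L)$ from $\mathbb Z$. So the count is $n_m$ when $\vartheta=0$.

For $m=m_j$ we have $m/L-1/2\equiv-1/(2L)$ modulo one. Since $1/(2L)<\vartheta_*/\pi<1/4$, the count is $n_m+1$ when $\vartheta=\vartheta_*$. ∎

**Proposition 7.** *Let $0\le\varepsilon_m<1/m$ for all large $m$. There are $t\in\mathcal T$ and $j_0$ such that on $\Gamma_t$:*

1. *for $j\ge j_0$ and $m\in\mathcal B_j$, we have $\min_n|h_{m,n}|\ge\varepsilon_m$;*
2. *equality holds for at least one $m$ in each of these blocks;*
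3. *$P_m$ is injective for all the remaining $m\ge0$.*

*Proof.* Enlarge $M$ so that, for $m\ge M$, the identities (2.2) are exact and $\varepsilon_m<1/m$. Choose $j_0$ so large that two conditions hold: the blocks with $j\ge j_0$ lie above $M$, and $P_m$ is injective for $m<M$ whenever $t_j=0$ for all $j<j_0$. The second condition can be met because these finitely many operators are injective on $\Gamma_0$.

Restrict to such $t$. Then Lemma 6 and (2.3) give assertion 3.

For $j\ge j_0$ define the continuous function
$$\Theta_j(t)=\min_{m\in\mathcal B_j}\Big(\min\{h_{m,n_m+1}(t),\,-h_{m,n_m}(t)\}-\varepsilon_m\Big).$$
By Lemma 6, $\Theta_j>0$ when $t_j=0$, and $\Theta_j<0$ when $t_j=1$, whatever the other coordinates are. The map
$$t_j\longmapsto\max\{0,\min\{1,t_j+\Theta_j(t)\}\},\qquad j\ge j_0,$$
is a continuous self-map of the Hilbert cube. By Schauder's theorem it has a fixed point. At that point every $\Theta_j$ vanishes, which proves assertions 1 and 2. ∎

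Negative modes have the same properties, by complex conjugation.

**Proof of Theorem 2.** Take $\varepsilon_m=0$. For infinitely many $m$ there is $\psi\ne0$ of mode $m$ with $H\psi=0$. By (2.2), $g=\widetilde TB\beta\psi$ satisfies $Pg=0$. It is smooth by (2.5), and it is nonzero because $T^*g=B\beta\psi$. Thus $\ker K$ is infinite-dimensional. ∎

From now on take $\varepsilon_m=R^{-2m}$, and fix the resulting surface $\Gamma=\partial\Omega$. On large modes, $Q^{-1}=c^{-1}B\beta H^{-1}\beta B$. With (2.3) and (2.5), this gives, for every $m\in\mathbb Z$,
$$\|P_m^{-1}\varphi\|_1\le C(1+|m|)^CR^{2|m|}\|\varphi\|_1.\tag{6.3}$$

Let $\mathcal M$ be the set of positive $m$ for which equality holds in Proposition 7. Since it meets every late block, the ratios of its consecutive elements tend to one. For $m\in\mathcal M$, choose $\psi_m$ with
$$\|\psi_m\|=1,\qquad H\psi_m=\pm R^{-2m}\psi_m.$$

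## 7. The resonant fields

**Lemma 8.** *After multiplication by unimodular constants, $\psi_m\to c_0(z+\ell_0)$ in $C^1(Z)$, where $c_0>0$. The functions $\psi_m(z)$ are bounded in $H^3$ on compact subintervals of the interior of $Z$.*

*Proof.* By (6.1), $\psi_m''+m^2w\psi_m=\Xi_m$ on $I$, where $\Xi_m=\rho\gamma(Y-H)\psi_m$ is bounded in $L^2(I)$. So $\psi_m$ is bounded in $H^2(Z)$. Commuting a localized $\partial_z$ with $Y$ gives the interior $H^3$ bound. The form identity also gives $\|\psi_m'\|_{L^2(I)}\le Cm$.

We show that the mass of $\psi_m$ outside $Z$ tends to zero. Let $z_*$ now denote the turning point of $w$.

*The convex parts.* Test the equation with $\bar\psi_m$ over $\{z<0\}$. The boundary term at $0$ is bounded. Hence $\psi_m$ is bounded in $H^1(z_L,0)$ and tends to zero in $L^2$ on $\{z<-\ell_0\}$. In particular, $\psi_m(-\ell_0)\to0$. Testing with a cutoff shows in the same way that $\psi_m$ and $m^{-1}\partial_s\psi_m$ tend to zero in $L^2$ on $\{z\ge z_*+\varepsilon\}$, for each $\varepsilon>0$.

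*The interval $[0,z_1]$.* Put $\hat z=z(1/m)\asymp1/\log m$. Consider a solution of (5.1) with $V=0$ and with data given at $z'\le\hat z$. By (5.4), it is bounded on $[z',\hat z]$ by $C(|\psi(z')|+\hat z|\psi'(z')|)$. Its amplitude $A$ at $\hat z$ obeys the same bound.

For $\hat z\le z'\le z\le z_1$, Lemma 5(i) gives
$$A(z)\le CA(z')\big(w(z')/w(z)\big)^{1/4}.$$
In this range the ratio $w(z')/w(z)$ is bounded, and $m\sqrt w\ge C^{-1}\log^2m$. Therefore the forward Cauchy kernel is $O(1/\log m)$ throughout $[0,z_1]$. Also $w(\hat z)\to0$. Duhamel's formula now shows that $\psi_m$ is uniformly bounded on $[0,z_1]$, and that $|\psi_m|+|\psi_m'|/m\to0$ locally uniformly on $(0,z_1]$.

*The turning region.* The function $\mathcal E=|\psi_m'|^2/m^2+w|\psi_m|^2$ satisfies
$$\mathcal E'=w'|\psi_m|^2+O_{L^1}(1/m).$$
Choose $\varepsilon$ so small that $w'<0$ on $[z_*-\varepsilon,z_*+2\varepsilon]$. Gronwall's inequality gives $\mathcal E\to0$ on $[z_1,z_*-\varepsilon]$. By the estimate for the convex parts, $\mathcal E\to0$ at suitable points of $[z_*+\varepsilon,z_*+2\varepsilon]$. Integrating $\mathcal E'$ from $z_*-\varepsilon$ to these points shows that the remaining mass tends to zero.

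Finally, (6.2) and the self-adjointness of $Y$ show that $\psi_m''\to0$ weakly inside $Z$. Every $C^1(Z)$ limit is therefore affine, vanishes at $-\ell_0$, and has norm one. ∎

**Lemma 9.** *Fix $d_0,\varepsilon>0$. Let $y\in\Gamma$, $d(p,y)\ge d_0+\varepsilon$ and $\operatorname{dist}(p,\Gamma)\ge\varepsilon$. Then the $m$-th Fourier coefficient of $\alpha\mapsto\Phi(p-O_\alpha y)$ is $O(e^{-|m|d_0})$, uniformly. The same holds for each derivative in $p$ and $y$.*

*Proof.* For $|\operatorname{Im}\alpha|\le d_0$, the holomorphic continuation of $|p-O_\alpha y|^2$ has real part at least
$$\Big(1-\frac{\cosh d_0}{\cosh(d_0+\varepsilon)}\Big)\big(r^2+r'^2+(z-z')^2\big).$$
The Newton and Kelvin kernels and their derivatives are therefore holomorphic and bounded in this strip. Shift the contour. ∎

For $m\in\mathcal M$ put $g_m=\widetilde TB\beta\psi_m$, and let $U_m=S\Lambda g_m$ be its exterior extension. By (2.2) and (2.5),
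$$\|Pg_m\|\le CR^{-2m},\qquad\|g_m\|_1\le Cm^C.\tag{7.1}$$

**Lemma 10.** *For each source in Theorem 1(a), we have $|\langle f,U_m\rangle|\ge C^{-1}r^{-m}$ for all large $m\in\mathcal M$.*

*Proof.* We may assume $p=(r,0,z_0)$. On the band, the symbol of $\Lambda\widetilde TB\beta$ is independent of $z$. At $(\xi_z,m)$ it equals
$$c_1m^2\mathbf e+O\big(m(1+|\xi_z|)+\xi_z^2\big),\qquad c_1\ne0.$$
Lemma 8 and pseudolocality give
$$\Lambda g_m=c_1m^2\big(\psi_m\mathbf e\,e^{im\theta}+O_{L^2}(1/m)\big)\tag{7.2}$$
near the circle $z=z_0$. The formula remains valid after one differentiation in $z$.

Let $S_0$ be the single layer potential of the Laplacian, acting on Cartesian components. The Kelvin matrix differs from $I/(4\pi\mu|y|)$ by a Hessian. So in (L),
$$\operatorname{curl}U_m=\mu^{-1}\operatorname{curl}S_0\Lambda g_m.$$
It therefore suffices to study $S_0\Lambda g_m$ in both models.

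Take a cutoff $\chi$, supported inside $Z$ and equal to one near $z_0$. By (4.2), (7.1) and Lemma 9, the contribution of $(1-\chi)\Lambda g_m$ at $p$ is exponentially smaller than $r^{-m}$.

For $p,y$ in the same meridian half-plane and $d=d(p,y)$, the classical integral formulas for toroidal functions give
$$\int_0^{2\pi}\frac{e^{in\alpha}\,d\alpha}{4\pi|p-O_\alpha y|}=\frac1{2\pi\sqrt{rr'}}\int_d^\infty\frac{e^{-nu}\,du}{\sqrt{2\cosh u-2\cosh d}}=\frac{e^{-nd}(1+O(1/n))}{\sqrt{8\pi n\,rr'\sinh d}}.$$
The expansion is locally uniform for $d>0$ and may be differentiated. Along the band, $d$ has the nondegenerate minimum $\log r$ at $z_0$. By Laplace's method and Lemma 8, the function $V_m=S_0(\chi\psi_me^{im\theta})$ satisfies
$$|V_m(p)|\asymp m^{-1}r^{-m},\qquad\nabla V_m(p)=\frac mrV_m(p)\big(-e_r+ie_\theta+o(1)\big).$$
The Cartesian components of the error in (7.2) have modes $m$ and $m\pm1$. By Cauchy–Schwarz, their relative contribution to the gradient is $O(m^{-3/4})$.

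If $a$ is real and not parallel to $e_z$, both $a\cdot(-e_r+ie_\theta)$ and $a\cdot((-e_r+ie_\theta)\times e_z)$ are nonzero. For these dipoles and torques, $|\langle f,U_m\rangle|\asymp m^2r^{-m}$.

For $a=e_z$ in (E), move $\partial_z$ onto the density by integrating by parts. The differentiated form of (7.2) and the convergence $\psi_m'\to c_0$ give $|\partial_zU_m(p)|\asymp mr^{-m}$.

In (L) we have in particular $|\nabla U_m(p)|\ge C^{-1}m^2r^{-m}$. Within a bounded set of real matrices, those with $|\mathsf M:\nabla U_m(p)|<m^{-2}|\nabla U_m(p)|$ have measure $O(m^{-2})$. The Borel–Cantelli lemma completes the proof. ∎

## 8. Proof of Theorem 1

The geometric assertions follow from (4.2). Put $F=\Phi*f$ and $v_\delta=u_\delta|_\Gamma$. The transmission problem is equivalent to
$$(P+i\delta\Lambda_-)v_\delta=\Lambda F,\qquad u_\delta=F+S\Lambda(v_\delta-F)\ \text{ outside }\Omega.\tag{8.1}$$
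Also $E_\delta=\delta(\Lambda_-v_\delta,v_\delta)$. The first equation in (8.1) can be written
$$\big(2K+i\delta(\tfrac12-K)\big)v_\delta=F.$$
For $|x|\le\frac12$ and $\delta\le1$, we have $|2x+i\delta(\frac12-x)|\ge C^{-1}(|x|+\delta)$.

Let a superscript $(m)$ denote the component of mode $m$. The spectral theorem gives
$$\|v_\delta^{(m)}\|_{1/2}\le C\min\big\{\delta^{-1}\|F^{(m)}\|_{1/2},\ \|P_m^{-1}\Lambda F^{(m)}\|_{1/2}\big\}.$$
It also gives $v_\delta^{(m)}\to P_m^{-1}\Lambda F^{(m)}$ in $H^{1/2}$ for each $m$. By Lemma 9 and (6.3), for every $1<r_0<r_f$,
$$\|v_\delta^{(m)}\|_{1/2}\le Cr_0^{-|m|}\min\{\delta^{-1},R^{2|m|}\}.\tag{8.2}$$

**Part (b).** On the given closed set, choose $1<r_1<\inf r_\Gamma$ and $1<r_0<r_f$ with $r_0r_1>R^2$. By Lemma 9 and (8.2), the mode-$m$ part of $u_\delta-F$, and each of its derivatives, is
$$O\big((R^2/(r_0r_1))^{|m|}\big)$$
on that set, uniformly in $\delta$. Each mode converges, so the sum converges uniformly.

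**Part (c) and the upper bound in (a).** Let $0\le\alpha\le1$ satisfy $R^{2\alpha}<r_f$. Since $\min\{\delta^{-1},R^{2|m|}\}\le\delta^{\alpha-1}R^{2\alpha|m|}$, estimate (8.2) gives
$$E_\delta\le C\delta^{2\alpha-1}.$$
If $r_f>R$, take $\alpha>1/2$; this proves (c). If $r_f=r<R$, let $2\alpha$ increase to $\log r/\log R$.

**The lower bound in (a).** Let $m$ be the least element of $\mathcal M$ with $R^{-2m}\le\delta$. Since consecutive ratios in $\mathcal M$ tend to one,
$$m=(1+o(1))\frac{\log(1/\delta)}{2\log R}.$$
Pair (8.1) with $g_m$. Since $f$ is real, Lemma 10 and (7.1) give
$$C^{-1}r^{-m}\le|(\Lambda F,g_m)|=\big|(v_\delta^{(m)},(P-i\delta\Lambda_-)g_m)\big|\le Cm^C\delta\,\|v_\delta^{(m)}\|.$$
Fields of mode $m\ge2$ are orthogonal to constants and rigid motions. So $\Lambda_-$ is uniformly coercive on them, by the Poincaré or Korn inequality. Hence
$$E_\delta\ge C^{-1}\delta\|v_\delta^{(m)}\|^2\ge C^{-1}m^{-C}\delta^{-1}r^{-2m}=\delta^{-1+\frac{\log r}{\log R}+o(1)}.$$
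This completes the proof. ∎

### Invisibility of a polarizable particle

Let $f$ be as in Theorem 1(a), and write $u_\delta[f]$ for its field. Illuminate the structure by any source $f_0$ with $r_{f_0}>R^2/r$; every sufficiently distant source qualifies. A particle at $p$ with polarizability $\alpha\ne0$ acts as a source $s_\delta f$, where
$$s_\delta=\alpha\big\langle f,\ u_\delta[f_0]+s_\delta(u_\delta[f]-\Phi*f)\big\rangle.$$
By part (b), $\langle f,u_\delta[f_0]\rangle$ is bounded. By (8.1),
$$|\operatorname{Im}\langle f,u_\delta[f]-\Phi*f\rangle|=E_\delta.$$
Thus $s_\delta=O(1/E_\delta)\to0$. By part (b) again, the whole change in the field caused by the particle, namely $s_\delta u_\delta[f]$, tends to zero uniformly outside a fixed ball.
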